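\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.9cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\rme}{\mathrm e}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Power-free parts of sums of two $S$-units]{Effective bounds for the power-free part of a sum of two $S$-units, with applications to roots of rational numbers and to Ramanujan--Nagell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ lie in a finitely generated subgroup of $\Q^*$, and assume that the numerator of $u-1$ is $d$ times a perfect power. We prove that the logarithmic height of $u$ is effectively $O((\log d\,\log\log d)^3)$, where the theory of linear forms in logarithms gives a power of $d$. For instance, the squarefree part of $2^m-1$ exceeds $\exp(c\,m^{1/3}/\log m)$ for large $m$. It follows that generalized Ramanujan--Nagell equations can be solved in polynomial time. We also improve Liouville's exponent for the approximation to real and $p$-adic $n$-th roots of $a/b$ by rational numbers whose denominators are powers of a given integer. The saving is the reciprocal of a power of $\log ab$, instead of the reciprocal of a regulator. The proofs use no linear forms in logarithms.
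\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a real algebraic number of degree $n\ge2$, let $g\ge2$ be an integer, and let $y$ run through the powers of $g$. Liouville's theorem gives $|\xi-x/y|\gg_\xi y^{-n}$ for every integer $x$. Ridout \cite{Ri} replaced $n$ by $1+\eps$, but his result is ineffective. The theory of linear forms in logarithms yields an effective inequality
\begin{equation}\label{eq:intro}
\Bigl|\xi-\frac xy\Bigr|\gg_{\xi,g} y^{-n(1-\delta)}
\end{equation}
with a small positive $\delta$; see \cite{Fe,BeBu} and the survey \cite{BuB}. For $\xi=\sqrt[n]{a/b}$, proving \eqref{eq:intro} amounts to bounding $m$ in the equation
\begin{equation}\label{eq:RN}
b\,x^n+k=a\,g^m .
\end{equation}

Very good estimates are known in special situations: when $a/b$ is close to $1$ \cite{BoMu,Bu16}, when $n$ is large compared with $\log ab$, and when a numerical accident makes the hypergeometric method applicable \cite{Beu,BaBe}. Otherwise, one factors \eqref{eq:RN} over a number field which depends on the coefficients, and the class number and the regulator of this field enter the estimates. Their product can be as large as a power of the coefficients. Accordingly, the known upper bounds for $m$ and for $1/\delta$ are polynomial in $ab$; see \cite{EG} and, for recent work, \cite{Pa26a,Bu26}. The $abc$ conjecture predicts a bound for $m$ which is linear in $\log|abk|$. The simplest instance of this exponential gap is the equation
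\begin{equation}\label{eq:model}
2^m-1=d\,x^2 .
\end{equation}
One expects that $d>2^{(1-\eps)m}$ for large $m$ but, as far as we know, no lower bound growing faster than every power of $m$ has been established.

Our purpose is to eliminate class numbers and regulators from these questions. The main result, Theorem~\ref{th:main}, gives bounds which are polynomial in the \emph{logarithms} of the coefficients, uniformly in $n\ge2$. In \eqref{eq:model}, it gives $\log d\gg m^{1/3}/\log m$.

Let us describe the proof in the case of \eqref{eq:model}. Let $K<m$ be a parameter. By the box principle, there is a multiplier $x_0\le K$ such that, for $r\approx m/K$ values of $j$ less than $m$, the integer $x_02^j$ is congruent modulo $x$ to an integer of size at most $x/K$. Together with $x_0$, these residues define a point of the $r$-dimensional projective space whose height, suitably twisted, is smaller than expected by a factor $K$. On the other hand, we show that this factor is at most about $\sqrt{rm}$ as soon as $r$ is a little larger than $\log d$. Hence $m/r\ll\sqrt{rm}$, that is, $m\ll r^3$. The number $d$ affects only one of the $r+1$ coordinates, and this is why only its logarithm appears.

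Several earlier ideas are used. The general scheme, in which fractional powers of a solution are approximated by rational numbers, comes from Bombieri's equivariant Thue--Siegel principle \cite{Bo}; see also \cite{BiBu}. Stewart \cite{St} showed that one can gain by introducing many auxiliary variables. Our auxiliary polynomial is an interpolation determinant in the sense of Laurent \cite{La}. Its non-vanishing is deduced from semistability, in the spirit of Faltings and W\"ustholz \cite{FW}. The bundle which occurs is a parabolic bundle \cite{MS}, and our condition on its weights is the interlacing condition of Beukers and Heckman \cite{BH}. The shape of the estimate was suggested by the restriction theorems of Bogomolov and Langer \cite{Lan} and by the arithmetic Bogomolov inequality \cite{Mo}. However, the only deep result we quote is that, on a complex curve, the symmetric powers of a semistable vector bundle are semistable.

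Throughout, $h$ is the logarithmic height, $h^*=\max\{h,1\}$, and $v_p$ is the $p$-adic valuation. The constants $c_1,c_2,\dots$ and those implied by $\ll$ and $\gg$ are positive and effectively computable. They are absolute unless a dependence is indicated.

\section{The power-free part of a sum of two $S$-units}

\begin{theorem}\label{th:main}
Let $s\ge1$ and $n\ge2$ be integers. Let $\gamma_0,\dots,\gamma_s$ be non-zero rational numbers and $b_1,\dots,b_s$ be integers such that
\[
u:=\gamma_0\gamma_1^{b_1}\cdots\gamma_s^{b_s}\ne1 .
\]
Let $d$ be a positive integer divisible by every prime $p$ for which $v_p(u)$ is positive, and by every prime $p$ for which $v_p(u-1)$ is positive and not a multiple of $n$. Set
\[
\Omega=h^*(\gamma_1)\cdots h^*(\gamma_s),\qquad W=\log(3\Omega\log 3d).
\]
Then
\begin{equation}\label{eq:main}
h(u)\le c_1^{\,s}\,\Omega^2\,W^3\,(W+\log d)^3\,h^*(\gamma_0).
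\end{equation}
\end{theorem}

The bound does not depend on $n$. It is linear in $h^*(\gamma_0)$, which is what is needed to improve Liouville's exponent.

\begin{corollary}\label{co:pf}
Let $a>b\ge1$ be coprime integers. There are effectively computable positive numbers $c(a)$ and $m_0(a)$ such that, for $m\ge m_0(a)$ and $n\ge2$, the product of the primes whose exponent in $a^m\pm b^m$ is not a multiple of $n$ exceeds
\[
\exp\Bigl(c(a)\,\frac{m^{1/3}}{\log m}\Bigr).
\]
\end{corollary}

In particular, this is a lower bound for the discriminant of $\Q(\sqrt{a^m\pm b^m})$. Fields of this kind are studied in \cite{LS}.

\begin{corollary}\label{co:abc}
Let $a,b,d,x$ be non-zero integers with $\gcd(a,b)=1$ and $a+b=d\,x^n$ for some $n\ge2$. Let $G$ be the product of the primes dividing $abd$. For every $\eps>0$, we have
\[
\log\max\{|a|,|b|\}\ll_\eps(\log 3G)^{3+\eps}\prod_{p\mid ab}(c_2\log p)^{2+\eps}.
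\]
\end{corollary}

When $ab$ has a bounded number of prime factors, this bound is polynomial in $\log G$. In every case it is $\ll_\eps G^\eps$. For comparison, when $x=1$, Stewart and Yu \cite{SY} obtained $G^{1/3}(\log G)^3$, and Pasten \cite{Pa24} obtained subexponential bounds under additional assumptions. As reported in \cite{Pa26b}, Zhang has recently proposed a proof of the bound $G^{o(1)}$ for $x=1$. Note that the prime factors of $x$ play no role in Corollary~\ref{co:abc}.

\section{Effective irrationality measures for roots of rational numbers}

No closeness of $a/b$ to $1$ and no lower bound for $n$ are required in this section.

\begin{theorem}\label{th:real}
Let $a,b,g,n$ be positive integers with $g,n\ge2$. Set $L=\log(8abg)$ and
\[
\delta=\frac{c_3}{(\log g)^2(L\log L)^3}.
\]
If $y$ is a power of $g$ and $x$ is an integer with $x/y\ne\sqrt[n]{a/b}$, then
\[
\Bigl|\sqrt[n]{\frac ab}-\frac xy\Bigr|\ge\frac{1}{3\cdot4^na^2b}\;y^{-n(1-\delta)} .
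\]
\end{theorem}

In the $p$-adic analogue, the dependence on $p$ is also logarithmic. The usual estimates for linear forms in $p$-adic logarithms involve a power of $p$.

\begin{theorem}\label{th:padic}
Let $a,b,g,n$ be positive integers with $g,n\ge2$. Let $p$ be a prime number and let $\xi\in\Q_p$ satisfy $\xi^n=a/b$. Set $L=\log(8abgp)$ and
\[
\delta=\frac{c_4}{(\log g\,\log p)^2(L\log L)^3}.
\]
If $y$ is a power of $g$ and $x$ is a non-zero integer coprime to $y$ with $bx^n\ne ay^n$, then
\[
|y\xi-x|_p\ge\frac1{12a^3b^2}\,\max\{|x|,y\}^{-n(1-\delta)} .
\]
\end{theorem}

The restriction on $y$ is essential to our method, which says nothing new about arbitrary denominators.

\section{Equations of Ramanujan--Nagell type}

\begin{theorem}\label{th:RN}
Let $a,b,k$ be non-zero integers and set $H=\max\{|a|,|b|,|k|,3\}$. For every $\eps>0$, all the solutions of
\begin{equation}\label{eq:RN2}
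b\,x^n+k=a\,y^m
\end{equation}
in integers $x\ne0$, $y\ge2$, $m\ge1$, $n\ge2$ satisfy
\[
m\ll_\eps(\log y)^{1+\eps}(\log H)^{4+\eps}.
\]
\end{theorem}

Perfect powers can be recognized in polynomial time. Thus, given $a,b,k,y$, the exponents $m$ for which \eqref{eq:RN2} is solvable can be listed in time polynomial in $\log(Hy)$.

Theorem~\ref{th:RN} also applies to Pillai's equation $y^m-x^n=k$, with $k$ fixed and $x,y,m,n\ge2$. Linear forms in two logarithms give $m\ll_k\log x$ and $n\ll_k\log y$. Hence the smaller exponent is $O(\sqrt{\log X})$, where $X=y^m$. By Theorem~\ref{th:RN}, both exponents are $O((\log X)^{1/2+\eps})$.

We end with the Nagell--Ljunggren equation.

\begin{theorem}\label{th:NL}
If $x,y,m,n\ge2$ are integers with $(y^m-1)/(y-1)=x^n$, then
\[
m\ll(\log y)^4(\log\log 3y)^3 .
\]
\end{theorem}

\section{Proof of Theorem 2.1}

We first state the estimate which takes the place of a lower bound for linear forms in logarithms. It is proved in Section~6.

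Let $r\ge1$ be an integer. Let $\sigma,\tau,\theta$ be rational numbers in $(0,\frac12]$ with $\tau\log(r+1)\le1$. Let $[\alpha_j,\beta_j)$, $0\le j\le r$, be non-empty, pairwise disjoint intervals with rational end points. Assume that $\beta_0=0$, that the intervals of index $j\ge1$ lie in $[0,\theta]$, and that
\begin{equation}\label{eq:lengths}
\sum_{j=0}^r(\beta_j-\alpha_j)=\sigma+2\tau,\qquad
2\tau\le\omega:=\sum_{j=1}^r(\beta_j-\alpha_j)\le3\tau .
\end{equation}
Then $\tau\le\frac14$ and $\alpha_0\ge-\frac12$, so the intervals are disjoint modulo $1$. Set
\[
\eta=\sqrt{\tau/\theta},\qquad R=\sqrt r/\eta .
\]

Let $u\ne0,1$ be a rational number. We say that a prime $p$ is \emph{close} if $|u-1|_p<1$, and that the place $\infty$ is \emph{close} if $|u-1|\le\frac12$. For a place $v$ of $\Q$, put $\mu_{j,v}=\max\{|u|_v^{\alpha_j},|u|_v^{\beta_j}\}$. Put $\eta_\infty=\eta$, and $\eta_v=1$ if $v$ is finite.

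\begin{theorem}\label{th:height}
Let $B_0,\dots,B_r$ be non-zero rational numbers. Set
\[
M_v=\begin{cases}
\max\bigl\{|B_0|_v\,|u-1|_v^{\sigma},\ \eta_v\max_{j\ge1}|B_j-B_0|_v\bigr\}&\text{if $v$ is close},\\[2pt]
\max\bigl\{|B_0|_v\,\mu_{0,v},\ \eta_v\max_{j\ge1}|B_j|_v\,\mu_{j,v}\bigr\}&\text{otherwise}.
\end{cases}
\]
Then $\prod_vM_v\gg R^{-\omega/\tau}$, with an absolute implied constant.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Choice of the parameters.} Let $c_5$ be a large constant, and let $c_6$ be large in terms of $c_5$. Define the integers
\[
\Theta=\bigl\lceil c_6^{\,s}\Omega^2W^3(W+\log d)^3\bigr\rceil,\quad
\lambda=\lceil6\log(d\Theta)\rceil,\quad T=\lambda\lceil\log\Theta\rceil,\quad r=2T+\lambda .
\]
We have $\log\Theta\ll(s\log c_6)W$, hence $r\ll(s\log c_6)^2W(W+\log d)$. Thus, if $c_6$ is large enough,
\begin{equation}\label{eq:Theta}
\Theta\ge c_5^{\,s}\,\Omega^2r^3 .
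\end{equation}
Put $U=h(u)$. We assume that $U\ge2\Theta\,h^*(\gamma_0)$ and derive a contradiction. Set
\[
N=\lceil U\rceil,\quad \sigma=\frac{\lfloor n/2\rfloor}{n},\quad\tau=\frac TN,\quad\theta=\frac\Theta N,\quad
\alpha_0=-\sigma+\frac\lambda N,\quad K=\Bigl\lfloor\frac{\Theta}{2^s\Omega r}\Bigr\rfloor .
\]
Then $\frac13\le\sigma\le\frac12$, $\tau\le\theta\le\frac12$, $\alpha_0\le-\frac1{12}$, $\tau\log(r+1)\le1$ and $1\le K\le\Theta$.

\smallskip
\emph{Rational approximations to fractional powers of $u$.} Divide $(\mathbf R/\Z)^s$ into at most $2^s\Omega$ boxes whose $i$-th side has length at most $1/h^*(\gamma_i)$. One box contains at least $\Theta/(2^s\Omega)\ge rK$ of the points $(mb_i/N)_i$, $0\le m<\Theta$. Subtracting the least of these $m$ from each of them, we get a set $\mathcal M$ of at least $rK$ integers in $[0,\Theta)$, and integers $b_{i,m}$, such that $|b_{i,m}-mb_i/N|\le1/h^*(\gamma_i)$ for $m\in\mathcal M$.

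Let $S$ be the set of primes with $v_p(u)\ne0$. Let $G_m$ be the positive rational number composed of primes of $S$ which has the same valuation as $\prod_{i\ge1}\gamma_i^{b_{i,m}}$ at each of them. For $p\in S$ and $m\in\mathcal M$, we have
\[
\Bigl|v_p(G_m)-\frac mN\,v_p(u)\Bigr|\le\eps_p:=\theta\,|v_p(\gamma_0)|+\sum_{i=1}^s\frac{|v_p(\gamma_i)|}{h^*(\gamma_i)} .
\]
Since $\theta\,h(\gamma_0)\le\frac12$, we get
\begin{equation}\label{eq:eps}
\sum_{p\in S}\eps_p\log p\le2s+1,\qquad |u|^{m/N}\le\rme^{2s+1}G_m .
\end{equation}

\smallskip
\emph{Construction of the point.} Write $u=u_1/u_2$ in lowest terms and set
\[
G'=\prod_{p\mid u_1}p^{\lceil-\alpha_0v_p(u)\rceil},\qquad q=\prod_{p\mid u_1-u_2}p^{\lfloor\sigma v_p(u-1)\rfloor}.
\]
No prime of $S$ divides $q$. Since $\sigma n$ is an integer, the assumptions on $d$ give
\begin{equation}\label{eq:Gq}
|u_1|^{-\alpha_0}\le G'\le d\,|u_1|^{-\alpha_0},\qquad |u_1-u_2|^\sigma\le d\,q .
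\end{equation}
For $m\in\mathcal M$, choose an integer $k_m\equiv G'G_m\pmod q$. Put $\varphi_m=(k_m-G'G_m)/q$ if $\infty$ is close, and $\varphi_m=k_m/q$ otherwise. By Dirichlet's theorem, for each $m$ there is an integer $x_0$ in $[1,K]$ such that $x_0\varphi_m$ is within $1/K$ of an integer. One and the same $x_0$ therefore serves for $r$ distinct elements $m_1,\dots,m_r$ of $\mathcal M$, say $|x_0\varphi_{m_j}-l_j|\le1/K$ with $l_j\in\Z$. For $1\le j\le r$, set
\[
B_0=x_0G',\qquad B_j=\frac{x_0k_{m_j}-l_jq}{G_{m_j}},\qquad\alpha_j=\frac{m_j}N,\qquad\beta_j=\frac{m_j+1}N .
\]
Conditions \eqref{eq:lengths} hold with $\omega=r/N$. We have $B_j\equiv B_0\pmod q$ and, by \eqref{eq:eps},
\begin{equation}\label{eq:leaves}
|B_j-B_0|\le\rme^{2s+2}\frac qK\ \text{ if $\infty$ is close},\qquad
|B_j|\,\mu_{j,\infty}\le\rme^{2s+2}\frac qK\ \text{ otherwise}.
\end{equation}
Observe also that $|u_1|,|u_2|\ge\rme^U/2$ if $\infty$ is close, and that $|u_1-u_2|\ge\rme^U/3$ otherwise.

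No $B_j$ is zero. Indeed, $B_j=0$ would force $q\mid x_0$, hence $q\le K\le\Theta$. If $\infty$ is close, \eqref{eq:Gq} and \eqref{eq:leaves} would then give $(\rme^U/2)^{1/12}\le\rme^{2s+2}$. If not, \eqref{eq:Gq} would give $(\rme^U/3)^{1/3}\le d\Theta$. Both inequalities contradict $U\ge c_5^{\,s}r^3$.

\smallskip
\emph{Local estimates.} For $p\in S$ we have $|B_0|_p\mu_{0,p}\le1$, so $M_p\le p^{\eps_p}\max\{1,|u|_p\}^{1/N}$. If $p$ is close, then $M_p\le|q|_p$. For every other prime, $M_p\le1$. Thus
\[
\prod_pM_p\le\rme^{2s+2}/q .
\]
By \eqref{eq:Gq}, whether or not $\infty$ is close, the first term in the definition of $M_\infty$ is at most
\[
2Kd^2q\,\rme^{-(\alpha_0+\sigma)U}\le2Kd^2q\,\rme^{-\lambda/2}\le2Kq\,\Theta^{-3}\le2\eta q/K,
\]
since $\eta=\sqrt{T/\Theta}$. With \eqref{eq:leaves}, this gives $M_\infty\le\rme^{2s+2}\eta q/K$, hence
\[
\prod_vM_v\le\rme^{4s+4}\,\eta/K .
\]
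On the other hand, $R^2=\Theta r/T\le3\Theta$ and $\omega/\tau\le2+1/\log\Theta$. So Theorem~\ref{th:height} gives $\prod_vM_v\gg1/\Theta$. Consequently,
\begin{equation}\label{eq:contest}
\frac{\Theta}{2^{s+1}\Omega r}\le K\ll\rme^{4s}\sqrt{r\Theta}.
\end{equation}
This contradicts \eqref{eq:Theta} if $c_5$ is large enough. Hence $U<2\Theta\,h^*(\gamma_0)$, which proves \eqref{eq:main}.
\end{proof}

Over a number field of degree $f$, the box principle would give only the $f$-th root of the left-hand side of \eqref{eq:contest}. This is why we work over $\Q$.

\section{Proof of Theorem 5.1}

We construct a polynomial with integer coefficients which does not vanish at $(B_0,\dots,B_r,u)$ and is small there at every place.

Set $t=\sigma+\tau$, $\bar\alpha=\sum_{j=0}^r\alpha_j$ and $\bar\beta=\sum_{j=0}^r\beta_j$. Let $D$ be an integer tending to infinity. In this section, the symbols $O$ and $o$ may depend on all the data of Theorem~\ref{th:height}. The letters $\ba,\bc$ denote $(r+1)$-tuples of non-negative integers with sum $D$, and $\rho$ is the number of such tuples. Put
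\[
\kappa=\frac{\rho D^2}{(r+1)(r+2)},\qquad\Delta=\tau\kappa .
\]
Then $\rho D=o(\Delta)$. The sum $\sum_\ba a_ia_j$ is $\kappa+o(\Delta)$ if $i\ne j$, and $2\kappa+o(\Delta)$ if $i=j$. Hence, for fixed real vectors $f,f'$,
\begin{equation}\label{eq:moments}
\sum_\ba(f\cdot\ba)(f'\cdot\ba)=\kappa\Bigl(\sum_jf_jf'_j+\sum_jf_j\sum_jf'_j\Bigr)+o(\Delta).
\end{equation}

We use variables $X_0,\dots,X_r$, and also $Z_0=X_0$, $Z_j=X_j-X_0$ for $j\ge1$. Let $\mathcal E$ be the $\Z$-module with basis
\[
E_{\ba,k}=Z^\ba\,y^{\lceil\alpha\cdot\ba\rceil}(y-1)^k,\qquad ta_0\le k\le D-\lceil\alpha\cdot\ba\rceil .
\]
As $\alpha_0$ is the least of the $\alpha_j$, the monomials $Z^\ba y^e$ with $e\ge\alpha\cdot\ba$ span the same space as the monomials $X^\ba y^e$ with $e\ge\alpha\cdot\ba$. So $\mathcal E\otimes\C$ consists of the linear combinations $F(X,y)$ of the $X^\ba y^e$, $\alpha\cdot\ba\le e\le D$, in which the coefficient of each $Z^\ba$ vanishes at $y=1$ to order at least $ta_0$.

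We consider two families of linear forms on this space.
\begin{itemize}
\item For $\beta\cdot\ba+3<e\le D$, let $\Lambda_{\ba,e}(F)$ be the coefficient of $X^\ba y^e$ in $F$.
\item Let $\bx=(1,x_1,\dots,x_r)$, and let $\mathbf e_0,\dots,\mathbf e_r$ be the standard basis of $\C^{r+1}$. For $0\le i<\tau c_0$, let $\Phi_{\bc,i}(F)$ be the coefficient of $T^\bc\zeta^i$ in
\[
F\bigl(T_0\bx+T_1\mathbf e_1+\dots+T_r\mathbf e_r,\ y(1+\zeta)\bigr).
\]
These forms depend on $(\bx,y)$.
\end{itemize}
Here and below, $c_0$ and $c_1$ denote coordinates of $\bc$. The number of forms $\Phi_{\bc,i}$ is $\ell=\tau\rho D/(r+1)+O(\rho)$. Write $B=(B_0,\dots,B_r)$.

\begin{lemma}\label{le:zero}
For $D\ge6$ and $(\bx,y)=(B/B_0,u)$, the forms $\Lambda_{\ba,e}$ and $\Phi_{\bc,i}$ are linearly independent on $\mathcal E\otimes\C$.
\end{lemma}

\begin{proof}
Let $N$ be a common denominator of $t,\tau$ and the $\alpha_j,\beta_j$. Let $C'$ be the projective line with coordinate $Y=y^{1/N}$. Let $C$ be the smooth projective curve with function field $\C(Y,(y-1)^{1/N},(y-u)^{1/N})$. It is a Galois cover $\pi:C\to\mathbf P^1$ of the $y$-line. Denote its degree over $C'$ by $\nu$.

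On $C'$, let $\mathcal V_0$ be the bundle of linear forms in $X$ generated by the $X_jY^e$, $N\alpha_j\le e\le N\beta_j$. It is a direct sum of line bundles, of total degree $N(t+\tau)$. In its pull-back to $C$, let $\mathcal V$ be the subsheaf of forms whose value at $A=(1,\dots,1)$ is divisible by $(y-1)^t$ above $y=1$, and whose value at $B$ is divisible by $(y-u)^\tau$ above $y=u$. Its colength is $\nu N(t+\tau)$, so $\deg\mathcal V=0$.

We claim that $\mathcal V$ is semistable. Otherwise it has a quotient bundle $\mathcal Q$ of negative degree. By the uniqueness of the Harder--Narasimhan filtration, we may assume that the kernel is Galois invariant, hence generically spanned by forms with coefficients in $\C(y)$. These forms define a quotient bundle $\mathcal Q_0$ of $\mathcal V_0$, and $\mathcal Q$ is the image of $\mathcal V$ in the pull-back of $\mathcal Q_0$. Therefore
\begin{equation}\label{eq:degQ}
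\deg\mathcal Q\ge\nu\bigl(\deg\mathcal Q_0-N(t+\tau)\bigr).
\end{equation}
Since $\mathcal Q_0$ is globally generated, it is a sum of line bundles of non-negative degrees. So $\mathcal Q$ is not the whole pull-back of $\mathcal Q_0$. This means that, at some point above $1$ (or above $u$), evaluation at $A$ (or at $B$) factors through the fibre of $\mathcal Q_0$. By invariance, the same holds at all the $N$ points of $C'$ where $Y^N=1$ (or $Y^N=u$).

Now consider the $N(t+\tau)$ sections $X_jY^e$, $N\alpha_j\le e<N\beta_j$, of $\mathcal V_0(-\infty)$. Their values $Y^e$ at $A$ (or $B_jY^e$ at $B$) are linearly independent functions on these $N$ points, because the exponents $e$ are distinct modulo $N$ and no $B_j$ is zero. Hence
\[
\deg\mathcal Q_0=\dim H^0(C',\mathcal Q_0(-\infty))\ge N(t+\tau).
\]
By \eqref{eq:degQ} we get $\deg\mathcal Q\ge0$, and the claim follows.

The symmetric powers of a semistable bundle on a smooth complex projective curve are semistable \cite[Corollary 6.4.14]{Laz}. Thus $\operatorname{Sym}^D\mathcal V$ is semistable of degree $0$.

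Near any point of the $y$-line, with local parameter $z$, the bundle $\mathcal V$ has a basis $(z^{f_j}L_j)_j$, where the $L_j$ are constant linear forms. The pair $(f,L)$ is $(\alpha,X)$ at $0$ and $(-\beta,X)$ at $\infty$. It is $(t\mathbf e_0,Z)$ at $1$, and $(\tau\mathbf e_0,T)$ at $u$, where $T_0=X_0$ and $T_j=X_j-x_jX_0$. Elsewhere $f=0$. Let $\mathcal S$ be the bundle on the $y$-line with local bases $(z^{\lceil f\cdot\ba\rceil}L^\ba)_\ba$. Then $\pi^*\mathcal S$ contains $\operatorname{Sym}^D\mathcal V\otimes\pi^*\mathcal O(-4)$ as a subsheaf of the same rank. By semistability, every quotient line bundle of $\mathcal S$ has degree at least $-4$. So $H^1(\mathbf P^1,\mathcal S(3\infty))=0$.

Let $\mathcal S'$ be obtained from $\mathcal S$ by dropping the condition at $u$ and allowing poles of order $D$ at $\infty$. Its space of global sections is $\mathcal E\otimes\C$, which therefore maps onto $\mathcal S'/\mathcal S(3\infty)$. The forms in the lemma are a system of coordinates on this quotient.
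\end{proof}

Let $\mathcal H\subset\mathcal E$ be the common kernel of the $\Lambda_{\ba,e}$. By Lemma~\ref{le:zero} and \eqref{eq:lengths}, its rank is
\[
\sum_\ba\bigl((\beta-\alpha)\cdot\ba-ta_0\bigr)+O(\rho)=\ell+O(\rho).
\]
We can thus choose $O(\rho)$ further forms $\Psi$, each of them the coefficient of some monomial $X^\ba y^e$, which complete the $\Phi_{\bc,i}$ taken at $(B/B_0,u)$ to a basis of the dual of $\mathcal H\otimes\C$. Let $P(\bx,y)$ be the determinant of the forms $\Phi_{\bc,i}$ and $\Psi$ on a $\Z$-basis of $\mathcal H$. Then
\[
P\in\Z[x_1,\dots,x_r,y,y^{-1}],\qquad P(B/B_0,u)\ne0 .
\]
We call the pairs $(\bc,i)$ the \emph{rows}.

\begin{lemma}\label{le:newton}
If $x_1^{g_1}\cdots x_r^{g_r}y^e$ occurs in $P$, then
\[
\sum_{j\ge1}(\alpha_j-\alpha_0)g_j+\Bigl(\alpha_0+\bar\alpha+\frac\tau2\Bigr)\Delta-o(\Delta)\le e\le
\sum_{j\ge1}\beta_jg_j+\Bigl(\bar\beta-\frac\tau2\Bigr)\Delta+o(\Delta).
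\]
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $P$ is a linear combination of the $\ell\times\ell$ minors of the matrix
\[
\Phi_{\bc,i}(X^\ba y^e)=\binom ei\,y^e\prod_{j\ge1}\binom{a_j}{c_j}x_j^{a_j-c_j},\qquad\alpha\cdot\ba\le e\le\beta\cdot\ba+3 .
\]
Give $y$ the weight $1$ and $x_j$ the weight $\alpha_0-\alpha_j$. The displayed entry has weight $\alpha\cdot\bc+(e-\alpha\cdot\ba)$. By \eqref{eq:moments}, the sum of $\alpha\cdot\bc$ over the rows is $(\alpha_0+\bar\alpha)\Delta+o(\Delta)$. If a minor has $\ell_\ba$ columns with a given $\ba$, then the sum of $e-\alpha\cdot\ba$ over its columns is at least
\[
\sum_\ba\frac{\ell_\ba(\ell_\ba-1)}2\ge\frac{\ell^2}{2\rho}-\frac\ell2\ge\frac{\tau\Delta}2-o(\Delta).
\]
This gives the lower bound. For the upper bound, give $x_j$ the weight $-\beta_j$, recall that $\beta_0=0$, and argue in the same way with $\beta\cdot\ba+3-e$.
\end{proof}

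\begin{lemma}\label{le:index}
Expand $P$ in powers of $x_1-1,\dots,x_r-1$ and $y-1$. If a term of total degree $g$ in the $x_j-1$ and of degree $h$ in $y-1$ occurs, then
\begin{equation}\label{eq:index}
g\le\Delta+o(\Delta),\qquad\sigma g+h\ge(\sigma+t)\Delta-o(\Delta).
\end{equation}
In particular, $h\ge t\Delta-o(\Delta)$.
\end{lemma}

\begin{proof}
Put $y=1+z$ and $x_j=1+\mu w_j$, where $w$ is a non-zero vector in $\C^r$. It is enough to show, uniformly in $w$, that $P$ lies in the $\C[[z]]$-module generated by the monomials $\mu^gz^h$ satisfying \eqref{eq:index}.

We use only that each element of $\mathcal H$ is a series in the $Z^\ba(y-1)^k$ with $k\ge ta_0$. A linear change of $Z_1,\dots,Z_r$ preserves this property and transforms the rows by a constant invertible matrix. So we may assume that $w=(1,0,\dots,0)$. We may also replace $y(1+\zeta)$ by $y+\zeta$ in the definition of $\Phi_{\bc,i}$, since this multiplies $P$ by a unit of $\C[[z]]$. The value of $\Phi_{\bc,i}$ on $Z^\ba(y-1)^k$ is then
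\[
\binom{a_1}{c_1}\binom ki\,\mu^{c_0-a_0}z^{k-i}\quad\text{if }(a_2,\dots,a_r)=(c_2,\dots,c_r),
\]
and $0$ otherwise. Thus $P$ is a $z$-adically convergent linear combination of the maximal minors of a block diagonal matrix.

Consider one block, in which $c_0+c_1=a_0+a_1=m$, say. It has $\tau m^2/2+O(m)$ rows. A non-zero maximal minor of it is a constant times $\mu^{g'}z^{h'}$, with
\[
g'=\sum_{\rm rows}c_0-\sum_{\rm columns}a_0,\qquad h'=\sum_{\rm columns}k-\sum_{\rm rows}i .
\]

Expand this minor along the groups of rows having the same $i$. On such a group, two columns with the same $a_0$ are proportional. In a non-zero term of the expansion, the columns attached to a group therefore have distinct values of $a_0$. On the rows of the group, $m-c_0$ takes the consecutive values $0,1,2,\dots$. Hence $\sum a_0\ge\sum(m-c_0)$, and
\[
g'\le\sum_{\rm rows}(2c_0-m)=\frac{\tau m^3}6+O(m^2).
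\]

Next, $\sigma g'+h'$ is the sum of $\sigma c_0-i$ over the rows plus the sum of $k-\sigma a_0$ over the columns. The first sum is $\sigma\tau m^3/3-\tau^2m^3/6+O(m^2)$. For a given $a_0$, the possible values of $k-\sigma a_0$ are at least $\tau a_0$ and differ by integers. So the sum of $\max\{0,\tau m-(k-\sigma a_0)\}$ over all possible columns is at most $\tau^2m^3/6+O(m^2)$. The second sum is therefore at least $\tau^2m^3/2-\tau^2m^3/6-O(m^2)$. We get
\[
\sigma g'+h'\ge(2\sigma+\tau)\frac{\tau m^3}6-O(m^2).
\]
Finally, we sum over the blocks. The sum of the $m^2$ is at most $\rho D$, and the sum of the $\tau m^3/6$ is $\tau\sum_\bc c_0c_1+o(\Delta)=\Delta+o(\Delta)$. Since $2\sigma+\tau=\sigma+t$, this gives \eqref{eq:index}.
\end{proof}

\begin{lemma}\label{le:size}
If $D$ is large enough, $|y|=\frac12$ and $|x_1|=\dots=|x_r|=1/\eta$, then
\[
|P(\bx,y)|\le\bigl(c_7\,2^{-\bar\alpha}R^{\omega/\tau}\bigr)^\Delta .
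\]
\end{lemma}

\begin{proof}
Let $P^+$ be the determinant of all the forms $\Lambda,\Phi,\Psi$ on the basis $(E_{\ba,k})$. Completing a basis of $\mathcal H$ to a basis of $\mathcal E$, we see that $P^+$ is $P$ times a non-zero integer. We bound $P^+$ by Hadamard's inequality, after modifying the forms $\Lambda$ and $\Phi$.

\smallskip
\emph{Norms.} For $\varrho>0$, equip the linear forms in $X$ with the Hermitian norm for which the $Z_j$ are orthogonal and
\[
\|Z_0\|_\varrho=\varrho^{-\alpha_0},\qquad\|Z_j\|_\varrho=R\,\varrho^{-\alpha_j}\quad(j\ge1).
\]
On forms of degree $D$ we use the associated unitarily invariant norm. That is, for every orthogonal basis $(L_j)$ of linear forms, the monomials $L^\ba$ are orthogonal and $\|L^\ba\|_\varrho^2=\frac{\ba!}{D!}\prod_j\|L_j\|_\varrho^{2a_j}$. On $\mathcal E\otimes\C$, we declare the $E_{\ba,k}$ to be orthogonal, of norm $2^k\|Z^\ba\|_1$. Thus, for $F=\sum_\ba Z^\ba y^{\lceil\alpha\cdot\ba\rceil}F_\ba(y)$, the number $\|F\|^2$ is the mean of $\sum_\ba\|Z^\ba\|_1^2|F_\ba|^2$ on the circle $|y-1|=2$. Each $\Psi$ has norm $\rme^{O(D)}$, so these forms contribute a factor $\rme^{o(\Delta)}$.

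\smallskip
\emph{The forms $\Lambda$.} In $F$, substitute $y=z+1$ and replace each $Z_j$ by $(1+1/z)^{-\alpha_j}Z_j$, where $|z|>1$. We obtain
\[
\widetilde F=\sum_\ba Z^\ba z^{\lceil\alpha\cdot\ba\rceil}(1+1/z)^{\lceil\alpha\cdot\ba\rceil-\alpha\cdot\ba}F_\ba(z+1)=\sum_{e\le D}\widetilde F_e(X)\,z^e .
\]
Integration over $|z|=2$ gives $\|\widetilde F_e\|_2\le3\cdot2^{-e}\|F\|$.

The substitution changes each $X_j$ by $O(1/z)$. So it turns $X^{\ba'}y^{e'}$ into $X^{\ba'}z^{e'}$ plus multiples of monomials $X^\ba z^e$ with $e<e'$, where $X^\ba$ differs from $X^{\ba'}$ in at most $e'-e$ factors. For these, $e-\beta\cdot\ba\le e'-\beta\cdot\ba'$. Hence the coefficients of $X^\ba$ in $\widetilde F_e$, for $\beta\cdot\ba+3<e\le D$, are obtained from the $\Lambda_{\ba,e}(F)$ by a unipotent transformation.

Apply the Gram--Schmidt process for $\|\cdot\|_2$ to the $X_j$, in decreasing order of $\beta_j$. We get an orthogonal basis $(X_j^*)$ in which $X_j^*-X_j$ is a combination of the $X_k$ with $\beta_k>\beta_j$. Let $\Lambda^*_{\ba,e}(F)$ be the coefficient of $(X^*)^\ba$ in $\widetilde F_e$. It is the coefficient of $X^\ba$ plus a combination of the coefficients of the $X^{\ba'}$ with $\beta\cdot\ba'<\beta\cdot\ba$. So we may replace the $\Lambda_{\ba,e}$ by the $\Lambda^*_{\ba,e}$ without changing $P^+$. With $\delta_j=\|X_j^*\|_2/\|Z_j\|_2$, we have
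\[
\|\Lambda^*_{\ba,e}\|\le\frac{3}{2^e\,\|Z^\ba\|_2\,\delta^\ba},\qquad\prod_{j=0}^r\delta_j=1,\qquad
\delta_j^2\le\frac{\|Z_j+Z_0\|_2^2}{\|Z_j\|_2^2}\le1+\frac4{R^2}\quad(j\ge1).
\]

Up to a factor $2$, the norm of $E_{\ba,k}$ is $2^e\|Z^\ba\|_2$, where $e=k+\lceil\alpha\cdot\ba\rceil$ runs from $\alpha\cdot\ba+ta_0+O(1)$ to $D$. For the $\Lambda^*_{\ba,e}$, the index $e$ runs from $\beta\cdot\ba+O(1)$ to $D$. Put $f=\beta-\alpha-t\mathbf e_0$, so that $f_0=\tau-\omega$ and $\sum_jf_j=\tau$. The logarithm of $\prod\|E_{\ba,k}\|\prod\|\Lambda^*_{\ba,e}\|$ is then at most
\[
\sum_\ba(f\cdot\ba)\Bigl(\log\|Z^\ba\|_1+\bigl(ta_0+\tfrac12f\cdot\ba\bigr)\log2\Bigr)-\sum_\ba(D-\beta\cdot\ba)\log\delta^\ba+o(\Delta).
\]
Set $J=\frac\tau2\sum_\ba a_0\log(D!/\ba!)$. By symmetry and \eqref{eq:moments}, we have, up to terms $o(\Delta)$,
\begin{align*}
\sum_\ba(f\cdot\ba)\log\|Z^\ba\|_1&=-J+\kappa(\omega+\tau r)\log R,\\
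\sum_\ba(f\cdot\ba)\bigl(ta_0+\tfrac12f\cdot\ba\bigr)&=\kappa\Bigl(t(2\tau-\omega)+\tfrac12\sum_jf_j^2+\tfrac12\tau^2\Bigr)\le7\tau^2\kappa\le2\Delta,\\
-\sum_\ba(D-\beta\cdot\ba)\log\delta^\ba&=\kappa\sum_{j\ge1}\beta_j\log\delta_j\le\frac{2\kappa\theta r}{R^2}=2\Delta .
\end{align*}
Therefore
\begin{equation}\label{eq:first}
\log\Bigl(\prod\|E_{\ba,k}\|\prod\|\Lambda^*_{\ba,e}\|\Bigr)\le-J+\Delta\Bigl(\Bigl(\frac\omega\tau+r\Bigr)\log R+4\Bigr)+o(\Delta).
\end{equation}

\smallskip
\emph{The forms $\Phi$.} Equip $\C^{r+1}$ with the norm dual to $\|\cdot\|_{1/2}$. Then
\[
1\le\|\bx\|^2=2^{-2\alpha_0}+\sum_{j\ge1}\frac{|x_j-1|^2}{2^{2\alpha_j}R^2}\le2+\frac{4r}{\eta^2R^2}=6 .
\]
Let $\mathbf v_1,\dots,\mathbf v_r$ be orthonormal and orthogonal to $\bx$. Define $\Phi^*_{\bc,i}$ like $\Phi_{\bc,i}$, with $\mathbf v_j$ in place of $\mathbf e_j$. Let $\Gamma$ be the matrix expressing $\mathbf e_1,\dots,\mathbf e_r$ in terms of the $\mathbf v_j$, modulo $\bx$. Since $\det(\bx,\mathbf e_1,\dots,\mathbf e_r)=1$, we have
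\[
|\det\Gamma|^{-1}=|\det(\bx,\mathbf v_1,\dots,\mathbf v_r)|=\|\bx\|\,R^r2^{\bar\alpha}.
\]
For each $i$, the form $\Phi_{\bc,i}$ is a combination of the $\Phi^*_{\bc',i}$ with $c'_0\ge c_0$. The matrix of this transformation is block triangular, and its diagonal blocks are the symmetric powers $\operatorname{Sym}^{D-c_0}\Gamma$. So $P^+$ is equal to the determinant formed with the $\Phi^*_{\bc,i}$, multiplied by $\det\Gamma$ raised to the power $\sum_{\rm rows}c_1=\Delta+o(\Delta)$.

Let $|\zeta|=1/(4r+4)$ and $y'=y(1+\zeta)$. Then $|y'-1|\le25/16<2$ and $|y'|^{\lceil\alpha\cdot\ba\rceil}2^{\alpha\cdot\ba}\le\rme^{D/(r+1)}$. Hence $\|F(X,y')\|_{1/2}\ll\rme^{D/(r+1)}\|F\|$, and Cauchy's inequality gives
\[
\|\Phi^*_{\bc,i}\|\ll\|\bx\|^{c_0}\,(D!/\bc!)^{1/2}\,(4r+4)^i\,\rme^{D/(r+1)} .
\]
Up to $o(\Delta)$, the sums over the rows of $c_0$, of $\frac12\log(D!/\bc!)$, of $i$ and of $D/(r+1)$ are respectively $2\Delta$, $J$, $\tau\Delta$ and $\frac{r+2}{r+1}\Delta$. Moreover $\tau\log(4r+4)\le2$. Including the power of $\det\Gamma$, the forms $\Phi$ thus contribute to $\log|P^+|$ at most
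\[
J+\Delta\bigl(\log\|\bx\|-r\log R-\bar\alpha\log2+4\bigr)+o(\Delta).
\]
Adding this to \eqref{eq:first} proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:height}]
By Lemma~\ref{le:index}, there are integers $\Delta'=\Delta+o(\Delta)$ and $h_0=t\Delta+o(\Delta)$ such that $P$ has degree at most $\Delta'$ in $x_1,\dots,x_r$ and is divisible by $(y-1)^{h_0}$. With $e_0=\lfloor(\bar\alpha+\tau/2)\Delta\rfloor$, set
\[
Q(X,y)=X_0^{\Delta'}\,y^{-e_0}(y-1)^{-h_0}P(X/X_0,y)\in\Z[X,y,y^{-1}].
\]
This is a form of degree $\Delta'$ in $X$, and $Q(B,u)\ne0$. From now on, $\ba$ has sum $\Delta'$. Put $H=R^{\omega/\tau}$. The polynomial $Q$ has the following properties.
\begin{itemize}
\item[(i)] If $X^\ba y^e$ occurs in $Q$, then $\alpha\cdot\ba-o(\Delta)\le e\le\beta\cdot\ba+o(\Delta)$. This follows from Lemma~\ref{le:newton}, since $\bar\beta-\bar\alpha=t+\tau$.
\item[(ii)] The coefficient $Q_\ba(y)$ of $Z^\ba$ in $Q$ vanishes at $y=1$ to order at least $\sigma a_0-o(\Delta)$. This follows from Lemma~\ref{le:index}, with $g=\Delta'-a_0$.
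\item[(iii)] The coefficient of $X^\ba y^e$ in $Q$ has absolute value at most $(c_8H)^\Delta\eta^{\Delta'-a_0}$. This follows from Lemma~\ref{le:size}, Cauchy's inequality and (i).
\end{itemize}

At a prime $p$, we get $|Q(B,u)|_p\le M_p^{\Delta'}\rme^{o(\Delta)}$, from (ii) if $p$ is close and from (i) otherwise. The factor $\rme^{o(\Delta)}$ is needed only for the finitely many $p$ at which $u$ or $u-1$ is not a unit.

If $\infty$ is not close, then (i) and (iii) give $|Q(B,u)|\le(c_8HM_\infty)^\Delta\rme^{o(\Delta)}$, since $Q$ has $\rme^{o(\Delta)}$ terms. Suppose that $\infty$ is close. By (i) and (iii), we have $|Q|\le(c_9H)^\Delta$ when $|y-1|=\frac12$, $|Z_0|=1$ and $|Z_j|=1/\eta$ for $j\ge1$. Cauchy's inequality, (ii) and Schwarz's lemma give
\[
|Q_\ba(u)|\le(c_9H)^\Delta\,\eta^{\Delta'-a_0}\,(2|u-1|)^{\sigma a_0}\,\rme^{o(\Delta)} .
\]
In both cases, $|Q(B,u)|\le(c_{10}HM_\infty)^\Delta\rme^{o(\Delta)}$.

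We apply the product formula to the non-zero rational number $Q(B,u)$, take $\Delta$-th roots and let $D$ tend to infinity. This gives $c_{10}H\prod_vM_v\ge1$.
\end{proof}

\section{Proofs of the other results}

\begin{proof}[Proof of Corollaries~\ref{co:pf} and \ref{co:abc}]
Let $d'$ be the product in Corollary~\ref{co:pf}. Theorem~\ref{th:main}, with $u=\mp(b/a)^m$, $s=1$ and $d=bd'$, gives
\[
m\ll_a(\log3d'\,\log\log16d')^3,
\]
and Corollary~\ref{co:pf} follows.

For Corollary~\ref{co:abc}, we may assume that $|ab|>1$. Take $u=-a/b$ and $\gamma_0=\pm1$, let $\gamma_1,\dots,\gamma_s$ be the primes dividing $ab$, and apply Theorem~\ref{th:main} with $G$ in place of $d$. It remains to note that $W^6\ll_\eps(\Omega\log3G)^\eps$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:real} and \ref{th:padic}]
In Theorem~\ref{th:real}, put $\xi=\sqrt[n]{a/b}$. We may assume there that $|\xi-x/y|<\xi$, so that $x>0$. In both theorems, $k=ay^n-bx^n$ and $x$ are then non-zero. Put $u=ay^n/k$, so that $u-1=bx^n/k$. A prime not dividing $abg$ at which $u-1$ has positive valuation divides $x$ and does not divide $k$. Hence we may take $d=abg$ in Theorem~\ref{th:main}. In both cases below, $W\ll\log L$.

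In the real case, take $\gamma_0=a/k$ and $\gamma_1=g$. We get
\[
n\log y\le h(u)+h(\gamma_0)\le\delta^{-1}\log(3a|k|)
\]
if $c_3$ is small enough. Since $|k|\le nb(2\xi)^{n-1}y^n|\xi-x/y|\le4^nab\,y^n|\xi-x/y|$, Theorem~\ref{th:real} follows.

In the $p$-adic case, write $k=k'p^j$ with $p\nmid k'$, and take $\gamma_0=a/k'$, $\gamma_1=g$, $\gamma_2=p$. Put $X=\max\{|x|,y\}$. Since $1-1/u=(b/a)(x/y)^n$, we get
\[
n\log X\le h(u)+\log(2ab)\le\delta^{-1}\log(6a^2b|k'|)
\]
if $c_4$ is small enough. As $|b\xi^i|_p\le1$ for $0\le i\le n$, we have
\[
|y\xi-x|_p\ge|k|_p=\frac{|k'|}{|k|}\ge\frac{|k'|}{2ab\,X^n},
\]
and Theorem~\ref{th:padic} follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:RN} and \ref{th:NL}]
For Theorem~\ref{th:RN}, take $u=(k/a)y^{-m}$, so that $u-1=-bx^n/(ay^m)$. If a prime $p\nmid abk$ satisfies $v_p(u-1)>0$, then $p\nmid y$ and $v_p(u-1)=nv_p(x)$. So Theorem~\ref{th:main} applies with $\gamma_0=k/a$, $\gamma_1=y$ and $d=|abk|$. It gives
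\[
m\log y\le h(u)+h(k/a)\ll(\log y)^2\,W^6(\log H)^4,
\]
where $W^6\ll_\eps(\log y\,\log H)^\eps$.

For Theorem~\ref{th:NL}, take $u=y^{-m}$, $\gamma_0=1$, $\gamma_1=y$ and $d=y-1$. We get
\[
m\log y\ll(\log y)^5(\log\log3y)^3. \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BaBe} M. Bauer and M. A. Bennett, \emph{Applications of the hypergeometric method to the generalized Ramanujan--Nagell equation}, Ramanujan J. 6 (2002), 209--270.

\bibitem{BeBu} M. A. Bennett and Y. Bugeaud, \emph{Effective results for restricted rational approximation to quadratic irrationals}, Acta Arith. 155 (2012), 259--269.

\bibitem{Beu} F. Beukers, \emph{On the generalized Ramanujan--Nagell equation I}, Acta Arith. 38 (1981), 389--410.

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem{BiBu} Yu. Bilu and Y. Bugeaud, \emph{D\'emonstration du th\'eor\`eme de Baker--Feldman via les formes lin\'eaires en deux logarithmes}, J. Th\'eor. Nombres Bordeaux 12 (2000), 13--23.

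\bibitem{Bo} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbf G_m$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 20 (1993), 61--89.

\bibitem{BoMu} E. Bombieri and J. Mueller, \emph{On effective measures of irrationality for $\sqrt[r]{a/b}$ and related numbers}, J. reine angew. Math. 342 (1983), 173--196.

\bibitem{Bu16} Y. Bugeaud, \emph{Effective irrationality measures for real and $p$-adic roots of rational numbers close to $1$, with an application to parametric families of Thue--Mahler equations}, arXiv:1602.05463.

\bibitem{BuB} Y. Bugeaud, \emph{$B'$}, arXiv:2209.00275.

\bibitem{Bu26} Y. Bugeaud, \emph{On the difference between perfect powers and integral $S$-units}, arXiv:2604.27490.

\bibitem{EG} J.-H. Evertse and K. Gy\H ory, Unit Equations in Diophantine Number Theory, Cambridge University Press, 2015.

\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.

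\bibitem{Fe} N. I. Feldman, \emph{An effective refinement of the exponent in Liouville's theorem}, Math. USSR Izv. 5 (1971), 985--1002.

\bibitem{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004), 251--276.

\bibitem{La} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994), 181--199.

\bibitem{Laz} R. Lazarsfeld, Positivity in Algebraic Geometry II, Springer, Berlin, 2004.

\bibitem{LS} F. Luca and I. E. Shparlinski, \emph{On quadratic fields generated by the Shanks sequence}, Proc. Edinburgh Math. Soc. 52 (2009), 719--729.

\bibitem{MS} V. B. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980), 205--239.

\bibitem{Mo} A. Moriwaki, \emph{Inequality of Bogomolov--Gieseker type on arithmetic surfaces}, Duke Math. J. 74 (1994), 713--761.

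\bibitem{Pa24} H. Pasten, \emph{The largest prime factor of $n^2+1$ and improvements on subexponential $ABC$}, Invent. Math. 236 (2024), 373--385.

\bibitem{Pa26a} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}, arXiv:2608.23559.

\bibitem{Pa26b} H. Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.

\bibitem{Ri} D. Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika 4 (1957), 125--131.

\bibitem{St} C. L. Stewart, \emph{On divisors of Lucas and Lehmer numbers}, Acta Math. 211 (2013), 291--314.

\bibitem{SY} C. L. Stewart and K. Yu, \emph{On the $abc$ conjecture, II}, Duke Math. J. 108 (2001), 169--181.

\end{thebibliography}

\end{document}
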